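\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\newtheorem{ques}[theor]{Question}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Dc}{\check{D}}
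\newcommand{\Hdg}{\operatorname{Hdg}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\NL}{\operatorname{NL}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\der}{{\rm der}}
\newcommand{\Rae}{\RR_{{\rm an},\exp}}

\begin{document}
\title{On the singularities of Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The locus where a Hodge class remains Hodge in a variation of Hodge
structure has a natural scheme structure, which can be singular or
non-reduced. Results of Zilber-Pink type control the dimension of these
schemes, but not their singularities.

For a variation with immersive period map and simple adjoint
Mumford-Tate group we prove a Bertini theorem valid for all Hodge loci at
once. Outside a fixed finite union of strict special subvarieties, every
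positive dimensional Hodge locus is a reduced local complete intersection
of the expected codimension, with isolated singularities. The integral
classes of self-intersection at most $T$ produce only $O(T^\varepsilon)$
singular points there.

In particular the non-reduced components of the Noether-Lefschetz locus
of surfaces of degree $d\geq 5$ in $\PP^3$ are not Zariski-dense. On one
dense Zariski-open set of surfaces, all local Noether-Lefschetz loci are
normal, and they are smooth at every surface not defined over $\Qbar$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation: Hodge loci as schemes}
Fix a smooth connected complex quasi-projective variety $S$ of positive
dimension, and a polarized variation of $\ZZ$-Hodge structure
$\VV=(\VV_\ZZ,\cV,F^\bullet,\nabla,Q)$ of weight zero on $S$. In other
weights one can work with $\VV\otimes\VV^\vee$. By a \emph{Hodge space} at
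$s\in S$ we mean a finite dimensional real vector space
$\Lambda\subset\bigoplus_{a\geq0}\VV_{s,\RR}^{\otimes a}$ of tensors of
type $(0,0)$. Its elements extend to flat sections near $s$. Requiring
these sections to lie in $F^0$ gives holomorphic equations, hence a germ
of complex analytic subspace
$$\Hdg(\Lambda)\subset (S,s),$$
the \emph{Hodge locus} of $\Lambda$. We do not replace it by its reduction.

A point of $S$ is \emph{Hodge generic} if its Mumford-Tate group has
maximal dimension, and an irreducible subvariety is Hodge generic if it
contains such a point. A closed irreducible subvariety is \emph{special}
if no larger one has the same generic Mumford-Tate group. By the theorem
of Cattani, Deligne and Kaplan \cite{CDK}, the points which are not Hodge
generic form a countable union of strict special subvarieties.

The oldest example is the primitive cohomology of the smooth surfaces
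$X\subset\PP^3$ of degree $d\geq5$. Let $U_d$ be their parameter space and
$\NS_0(X)$ the primitive part of the N\'eron-Severi group. For a non-zero
$\lambda\in\NS_0(X)$, the germ $\NL(\lambda):=\Hdg(\RR\lambda)$ is defined
in $U_d$ by $p_g=\binom{d-1}{3}$ equations. The components of the
Noether-Lefschetz locus having codimension $p_g$ are called general, and
the others exceptional. The general ones are dense \cite{CHM}. Voisin
\cite{Voi91} showed that there can be infinitely many exceptional ones,
and asked whether they are Zariski-dense. Her question was answered in
\cite{BKUNL}, as an application of the geometric Zilber-Pink theorem of
\cite{BKU}:

\begin{theor}[Baldi-Klingler-Ullmo] \label{BKU}
The exceptional components lie in a finite union of strict special
subvarieties of $U_d$.
\end{theor}

This theorem concerns the underlying sets, and the scheme structure is
explicitly left aside in \cite{BKUNL}. That structure is the one relevant
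to deformation theory, and it can be non-reduced \cite{Mac}, \cite{Dan}.
For $d\geq 6$, Dan even finds infinitely many different schemes
$\NL(\lambda)$ supported on the locus of surfaces containing two coplanar
lines. Green's infinitesimal criterion \cite[Prop.~5.20]{Voi} produces a
dense set of reduced components, but gives no information on the others.
The following scheme-theoretic form of Voisin's question has, to our
knowledge, remained open.

\begin{ques} \label{question}
Are the non-reduced components of the Noether-Lefschetz locus
Zariski-dense in $U_d$? More generally, which singularities of Hodge loci
remain after removing a suitable strict closed algebraic subset of $S$?
\end{ques}

By Sard's theorem the Hodge locus of almost every real class is smooth.
This does not help directly, as the rational classes have measure zero.

\subsection{Main results}
Let $\G$ be the generic Mumford-Tate group of $\VV$. We assume throughout:
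\begin{equation} \label{hyp}
\textit{the group $\G^\ad$ is $\QQ$-simple and the period map is an immersion.}
\end{equation}
The complexified Lie algebra $\fh$ of $\G^\der$ acts on each fiber of
$\VV$, and inherits a Hodge filtration from it.

\begin{defi} \label{expected}
Let $\Lambda$ be a Hodge space at $s$ and $\fm\subset\fh$ its annihilator.
The \emph{expected codimension} of $\Lambda$ is
$c(\Lambda):=\dim\fh/(\fm+F^0\fh)$. The \emph{degeneracy locus}
$\Deg(\Lambda)\subset\Hdg(\Lambda)$ is the subspace defined by the minors
of size $c(\Lambda)$ of the Jacobian matrix of the equations of
$\Hdg(\Lambda)$. We say that $\Lambda$ is \emph{transverse} at $s$ if
$s\notin\Deg(\Lambda)$.
\end{defi}

The space $\Deg(\Lambda)$ is given by a Fitting ideal, so it does not
depend on the choice of equations. We will see in Lemma~\ref{orbit} that
$c(\Lambda)$ equations suffice to define $\Hdg(\Lambda)$. Thus $\Lambda$
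is transverse at $s$ exactly when $\Hdg(\Lambda)$ is smooth of the
expected codimension. A class $\lambda$ is called transverse if
$\RR\lambda$ is.

\begin{theor} \label{main}
Assume \eqref{hyp}. There exist a finite union $Z$ of strict special
subvarieties of $S$ and an integer $m$ with the following property. For
every $s\in S-Z$ and every Hodge space $\Lambda$ at $s$, the germ
$\Deg(\Lambda)$ is empty or supported at $s$, and its length is at most
$m$.
\end{theor}

\begin{cor} \label{lci}
Let $\Lambda$ be a Hodge space at a point $s\in S-Z$. If $\Hdg(\Lambda)$
has positive dimension, then it is a reduced complete intersection of
codimension $c(\Lambda)$, smooth away from $s$. If it has dimension at
least two, then it is normal.
\end{cor}

Our second result shows that the remaining isolated singular points are
rare. The set $Z$ is the same as above; in particular it does not depend
on $\varepsilon$.

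\begin{theor} \label{count}
Assume \eqref{hyp}. For $T\geq1$ let $N(T)$ be the number of points
$s\in S-Z$ at which some Hodge class $\lambda\in\VV_{s,\ZZ}$ with
$Q(\lambda,\lambda)\leq T$ is not transverse. Then
$N(T)=O_\varepsilon(T^\varepsilon)$ for every $\varepsilon>0$.
\end{theor}

For comparison, the degree of the part of the Noether-Lefschetz locus of
$U_d$ defined by these classes grows at least like a positive power of
$T$ \cite{Urb}.

A Hodge locus of excess dimension is nowhere transverse, so
Theorem~\ref{main} recovers the geometric Zilber-Pink theorem of
\cite{BKU} under \eqref{hyp}. Its new content concerns the loci which
have the expected dimension. Tangencies have been treated as unlikely
intersections before in the case of curves: in elliptic surfaces
\cite{CDMZ}, \cite{UU}, in a two-dimensional torus \cite{MM}, and in split
semiabelian varieties \cite{BCO}. Those works obtain finiteness in their
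settings.

\begin{rem}
We do not prove that the isolated non-transverse points fail to be
Zariski-dense. They include the isolated atypical points, whose
non-density is an open case of the Zilber-Pink conjecture. This also
explains the simplicity assumption in \eqref{hyp}: Theorem~\ref{main} for
$S\times S$ would imply that non-density for $S$.
\end{rem}

\subsection{Examples}

\subsubsection{Example 1: surfaces in $\PP^3$}
The first part of Question~\ref{question} has a negative answer. More
precisely:

\begin{cor} \label{surfaces}
Let $d\geq5$. There is a finite union $Z_d$ of strict special subvarieties
of $U_d$ such that the following hold.
\begin{enumerate}
\item For all $X\in U_d-Z_d$ and all non-zero $\lambda\in\NS_0(X)$, the
germ $\NL(\lambda)$ is a normal complete intersection of codimension
$p_g$. It is smooth outside the $\PGL_4$-orbit of $X$.
\item If $X\in U_d-Z_d$ is not projectively equivalent to a surface
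defined over $\Qbar$, then the Kodaira-Spencer map and the cup product
induce a surjection
$$T_XU_d\longrightarrow\Hom(\NS_0(X),H^2(X,\cO_X)).$$
In particular every $\NL(\lambda)$ is smooth at $X$.
\item Up to projective equivalence, only $O_{d,\varepsilon}(T^\varepsilon)$
surfaces $X\in U_d-Z_d$ are singular points of some $\NL(\lambda)$ with
$|\lambda^2|\leq T$.
\end{enumerate}
\end{cor}

The examples of \cite{Mac} and \cite{Dan} show that one cannot in general
take $Z_d$ empty.

\subsubsection{Example 2: smaller families of surfaces}
Let $S\subset U_d$ be a smooth irreducible locally closed subvariety,
Hodge generic and nowhere tangent to the $\PGL_4$-orbits. It satisfies
\eqref{hyp}, and its Noether-Lefschetz loci have expected codimension
$p_g$ (see Section~\ref{proofsurfaces}). Outside $Z$ they are therefore
normal if $\dim S\geq p_g+2$, and are reduced curves if $\dim S=p_g+1$.
If $\dim S=p_g$ they are points, and those with $|\lambda^2|\leq T$ have
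multiplicity one away from $O_\varepsilon(T^\varepsilon)$ points of $S-Z$.

\subsection{Ingredients and strategy}

\subsubsection{Curves of tangency}
Hodge loci are preimages under the period map of orbits in the compact
dual. Up to translation by $\G(\CC)$ there are finitely many such orbits.
We consider all their complex translates. The points where the period
map is not transverse to one of them form an algebraic subset $\Sigma$ of
a principal bundle with flat connection over $S$. By a theorem of
Klingler and Otwinowska \cite{KO}, the union of the horizontal curves in
$\Sigma$ is algebraic.

Suppose that one of these curves passes over a Hodge generic point. The
Ax-Schanuel theorem then gives an open set of non-transverse translates,
which contradicts Sard's theorem. This proves Theorem~\ref{main}. The use
of this bundle for geometric Zilber-Pink problems follows Baldi and
Urbanik \cite{BU}, and openness statements were deduced from Ax-Schanuel
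in \cite{ES} and \cite{KU}. Here Sard's theorem takes the place of the
dimension count which defines an atypical intersection.

\subsubsection{Envelopes}
For Theorem~\ref{count} we use the counting theorem of Habegger and Pila
\cite{HP}, as is usual for unlikely intersections. Too many
non-transverse points would give an algebraic one-parameter family of real
classes, each non-transverse at a point which moves with the class. This
point traces an envelope of the corresponding Hodge loci. We show that the
period map is then non-transverse, along the envelope, to one fixed orbit
of a monodromy group. The previous step places the envelope in $Z$.

\subsection{Organization of the paper}
Section~\ref{notation} fixes notation. Section~\ref{orbits} describes the
orbits mentioned above, and Section~\ref{discs} contains the two results
we need on horizontal discs. Theorem~\ref{main}, Theorem~\ref{count} and
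Corollary~\ref{surfaces} are proved in the last three sections.

\section{Some notation} \label{notation}

\subsection{Period map and monodromy}
Let $V_\ZZ$ be a fiber of $\VV_\ZZ$, let $V=V_\ZZ\otimes\CC$, and put
$H=\G^\der(\CC)$. The period map is a holomorphic map
$\Phi:\tilde S\to\Dc$ from the universal cover of $S$ to a flag variety
$\Dc$, whose points are filtrations of $V$ and on which $H$ acts
transitively. We identify $T_F\Dc$ with $\fh/F^0\fh$. The Hodge
cocharacters $\mu_s$ lie in a single $\G(\CC)$-conjugacy class.

For a connected and simply connected open set $U\subset S$ we always fix
a lift to $\tilde S$. This identifies the fibers of $\VV$ over $U$ with
$V$, and we regard $\Phi$ as a map on $U$.

Let $Y\subset S$ be a closed irreducible subvariety with smooth locus
$Y^\circ$, and choose a point of $\tilde S$ over $Y^\circ$. Write
$\G_Y\subset\G$ for the generic Mumford-Tate group of $Y^\circ$, and $H_Y$
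for the complex points of the identity component of the Zariski-closure
of its monodromy group. We use two consequences of the theorem of the
fixed part, see \cite[Theorem~1]{An} and \cite[Section~3.1]{KO}:
\begin{itemize}
\item[(M1)] $H_Y$ is a normal subgroup of $\G_Y^\der(\CC)$, defined over
$\QQ$. In particular it is semisimple and normalized by $\G_Y$.
\item[(M2)] $\Phi$ maps the chosen connected component of the preimage of
$Y^\circ$ in $\tilde S$ into a single $H_Y$-orbit $E_Y\subset\Dc$.
\end{itemize}
If $\dim Y>0$ then $H_Y$ is non-trivial, by (M2) and because $\Phi$ is an
immersion. Hence (M1) and \eqref{hyp} give:
\begin{itemize}
\item[(M3)] If $Y$ is Hodge generic and $\dim Y>0$, then $H_Y=H$.
\end{itemize}

It suffices to prove Theorems~\ref{main} and \ref{count} on a finite
\'etale cover of $S$, since the image of a strict special subvariety lies
in a strict special subvariety. We may therefore assume that the
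monodromy group is contained in $H$, and that the local monodromies at
infinity are unipotent.

\subsection{The period torsor}
Let $P\to S$ be the bundle whose fiber at $s$ consists of the isomorphisms
$h\circ\varphi:\cV_s\to V$, where $\varphi$ is a parallel transport and
$h\in H$. As $\nabla$ is regular, $P$ is an algebraic principal
$H$-bundle with a regular flat connection. We write $T^hP\subset TP$ for
its horizontal subbundle and $\cL_x$ for the germ of the leaf through
$x\in P$. The map
$$r:P\to\Dc,\qquad p\mapsto p(F^\bullet\cV_s),$$
is algebraic. Over an open set $U$ as above we have $P_{|U}=U\times H$.
The leaves are the sets $U\times\{h\}$, and $r(s,h)=h\Phi(s)$. We denote
the second projection by $\kappa:U\times H\to H$. Although $\kappa$ is
transcendental, the kernel $T^hP$ of its differential is algebraic.

\section{Admissible orbits} \label{orbits}

\begin{defi}
An \emph{admissible orbit} is a subset $N\cdot F\subset\Dc$, where
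$N\subset H$ is a connected semisimple algebraic subgroup and $F$ is the
filtration defined by a conjugate $\mu$ of the Hodge cocharacters which
normalizes $N$.
\end{defi}

The stabilizer of $F$ in $N$ is parabolic, so an admissible orbit is a
smooth closed subvariety of $\Dc$. The orbits $E_Y$ are admissible by
(M1), because $\mu_s$ factors through $\G_{Y,\CC}$ for $s\in Y^\circ$.

\begin{lem} \label{finite}
There are admissible orbits $E_1,\dots,E_k$ such that every admissible
orbit is of the form $hE_j$ with $h\in H$.
\end{lem}

\begin{proof}
The group $H$ has finitely many conjugacy classes of connected semisimple
subgroups \cite{Ric}, so we may fix $N$. After conjugating by the
normalizer of $N$ in $\G(\CC)$, we may assume that $\mu$ takes values in a
fixed maximal torus of this normalizer. A torus of $\G(\CC)$ has only
finitely many cocharacters in a given $\G(\CC)$-conjugacy class. Finally,
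$\G(\CC)$ is the product of $H$ and its center, and the center acts
trivially on $\Dc$.
\end{proof}

\begin{lem} \label{orbit}
Let $\Lambda$ be a Hodge space at $s$. There is an admissible orbit $E$
through $\Phi(s)$, of codimension $c(\Lambda)$ in $\Dc$, such that
$\Hdg(\Lambda)=\Phi^{-1}(E)$ as germs of analytic spaces at $s$.
\end{lem}

\begin{proof}
Put $F=\Phi(s)$. Let $M$ be the identity component of the subgroup of $H$
fixing $\Lambda$ pointwise; its Lie algebra is $\fm$. The group $M$ is
defined over $\RR$ and normalized by $\mu_s$, hence by the Weil operator.
It is thus stable under adjunction for the Hodge metric, and so it is
reductive. The connected group $\mu_s(\CC^*)$ acts trivially on the
central torus of $M$, which therefore fixes $F$. Hence
$E:=M\cdot F=M^\der\cdot F$ is admissible. Its tangent space at $F$ is
$(\fm+F^0\fh)/F^0\fh$, so its codimension is $c(\Lambda)$.

Let $\Dc(\Lambda)\subset\Dc$ be the closed subscheme defined by the
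condition $\Lambda\subset F^0$. It contains $E$, and its preimage under
$\Phi$ is $\Hdg(\Lambda)$. Its Zariski tangent space at $F$ is
$$\{\xi\in\fh \;:\; \xi\Lambda\subset F^0\}/F^0\fh .$$
Write $\xi=\sum_p\xi^{p,-p}$. Since $\Lambda$ has type $(0,0)$, we have
$\xi\Lambda\subset F^0$ if and only if $\xi^{p,-p}\in\fm$ for all $p<0$.
So this tangent space is $T_FE$. A scheme containing a smooth subvariety
with the same tangent space at a point coincides with it near that point.
\end{proof}

It follows that $\Lambda$ is transverse at $s$ if and only if $\Phi$ is
transverse to $E$ at $s$. For a single class $\lambda\in V_\RR$, the proof
shows that $\xi\mapsto\xi\lambda$ embeds $T_F\Dc/T_FE$ in $V/F^0V$. Thus
$\lambda$ is transverse at $s$ if and only if
\begin{equation} \label{criterion}
\fh\lambda\subset d\Phi(T_sS)\lambda+F^0V .
\end{equation}

\section{Horizontal discs in the period torsor} \label{discs}

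\subsection{Algebraicity}
The first assertion of the next proposition is a case of
\cite[Theorem~6.1]{KO}. We include a proof by the standard semicontinuity
of multiplicities, because it also gives the second assertion.

\begin{prop} \label{algebraic}
Let $\Sigma\subset P$ be a closed subscheme. The set $A$ of points
$x\in\Sigma$ such that $\Sigma\cap\cL_x$ has positive dimension is
Zariski-closed. On $\Sigma-A$ the length of $\Sigma\cap\cL_x$ is bounded.
\end{prop}

\begin{proof}
Let $R_x$ be the local ring of $\Sigma\cap\cL_x$ at $x$, with maximal
ideal $\mathfrak n$. Let $A_l\subset\Sigma$ be the set of $x$ with
$\dim_\CC R_x\geq l$. By Nakayama's lemma this condition is equivalent to
$\dim_\CC R_x/\mathfrak n^l\geq l$.

Work Zariski-locally. Choose \'etale coordinates on $S$ and let
$\partial_1,\dots,\partial_n$ be the horizontal lifts of the coordinate
vector fields. They are algebraic. The Taylor coefficients along $\cL_x$
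of an equation $f$ of $\Sigma$ are the values at $x$ of the regular
functions $\partial^\alpha f/\alpha!$. Hence $R_x/\mathfrak n^l$ is the
cokernel of a matrix whose entries are regular functions of $x$, and
$A_l$ is Zariski-closed. The decreasing sequence $(A_l)$ is therefore
stationary. Its intersection is $A$, which proves both assertions.
\end{proof}

\subsection{A consequence of Ax-Schanuel}
The Ax-Schanuel theorem for period maps is due to Bakker and Tsimerman
\cite{BT}. We use the following version for principal bundles
\cite[Theorem~A]{BCFN}.

\begin{theor}[Bl\'azquez-Sanz, Casale, Freitag, Nagloo] \label{AS}
Let $N$ be a connected complex semisimple group. Let $P'\to Y'$ be an
algebraic principal $N$-bundle over a smooth irreducible variety, with a
regular flat connection whose monodromy is Zariski-dense in $N$. Let
$W\subset P'$ be an irreducible algebraic subvariety, and $B$ an
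irreducible analytic germ contained in $W$ and in a leaf. If the
projection of $B$ is Zariski-dense in $Y'$, then
$\dim W\geq\dim B+\dim N$.
\end{theor}

\begin{lem} \label{submersive}
Let $s:\Delta\to U$ be a non-constant holomorphic disc whose image lies in
the smooth locus of its Zariski-closure $Y\subset S$. Let $W\subset P$ be
the Zariski-closure of the horizontal disc $\gamma(t)=(s(t),1)$. For $t$
outside a discrete subset of $\Delta$, the variety $W$ is smooth at
$\gamma(t)$ and
$$d\kappa(T_{\gamma(t)}W)=\fh_Y:=\operatorname{Lie}H_Y .$$
\end{lem}

\begin{proof}
The variety $W$ is irreducible. Let $W^\circ$ be the dense Zariski-open
set of smooth points of $W$ at which $TW\to TP/T^hP$ has its maximal rank
$\rho$. Since $\gamma(\Delta)$ is Zariski-dense in $W$, the point
$x=\gamma(t)$ lies in $W^\circ$ for $t$ outside a discrete set. Fix such a
$t$. The fiber $B$ of $\kappa_{|W}$ at $x$ is a smooth germ of dimension
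$\dim W-\rho$. It contains the germ of $\gamma$, so its projection is
Zariski-dense in $Y$.

Let $P_Y$ be the Zariski-closure in $P_{|Y^\circ}$ of the leaf of
$P_{|Y^\circ}$ through $x$. It contains $W_{|Y^\circ}$. As the connection
is regular, $P_Y$ is the reduction of $P_{|Y^\circ}$ to the
Zariski-closure of its monodromy group. Near $x$ it is thus equal to
$(Y^\circ\cap U)\times H_Y$, and $d\kappa(T_xW)\subset\fh_Y$. Moreover
$P_Y$ is a principal $H_Y$-bundle, with Zariski-dense monodromy, over a
finite \'etale cover of $Y^\circ$. Theorem~\ref{AS} gives
$\rho\geq\dim H_Y$, so the inclusion is an equality.
\end{proof}

\section{Proof of Theorem~\ref{main}} \label{proofmain}

For an admissible orbit $E$ of codimension $c$, with normal bundle $N_E$,
let $\Deg(E)\subset\Phi^{-1}(E)$ be the analytic subspace of $\tilde S$
defined by the minors of size $c$ of $T\tilde S\to\Phi^*N_E$. Its points
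are those where $\Phi$ meets $E$ non-transversally. The following
statement covers the orbits $E_Y$ as well as those of Lemma~\ref{orbit};
this will be needed in Section~\ref{proofcount}.

\begin{prop} \label{key}
There exist a finite union $Z$ of strict special subvarieties of $S$ and
an integer $m$ such that, for every admissible orbit $E$, the local ring
of $\Deg(E)$ at any point over $S-Z$ has length at most $m$.
\end{prop}

\begin{proof}
By Lemma~\ref{finite} it is enough to treat the translates of a single
admissible orbit $E$. Let $c$ be its codimension. Let
$\Sigma\subset r^{-1}(E)$ be the closed subscheme of $P$ defined by the
minors of size $c$ of the algebraic map $T^hP\to r^*N_E$. Since
$r(s,h)=h\Phi(s)$, we have an equality of analytic spaces
\begin{equation} \label{slice}
\Sigma\cap(U\times\{h\})=(\Deg(h^{-1}E)\cap U)\times\{h\}.
\end{equation}

The map $r$ is a submersion, so $r^{-1}(E)$ is smooth. At a point $(s,h)$
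of $r^{-1}(E)$, the restriction $\kappa:r^{-1}(E)\to H$ is a submersion
if and only if $r(\cdot,h)$ is transverse to $E$ at $s$. Thus
$\Sigma_{|U}$ is the critical locus of this restriction. By Sard's
theorem, for every $U$,
\begin{equation} \label{sard}
\kappa(\Sigma_{|U}) \text{ has measure zero in } H .
\end{equation}

Let $A\subset\Sigma$ be the closed algebraic set of
Proposition~\ref{algebraic}. We claim that no point of $A$ lies over a
Hodge generic point of $S$. Otherwise $\Sigma$ contains a non-constant
horizontal disc $t\mapsto(s(t),h)$ with $s(0)$ Hodge generic. The
Zariski-closure $Y$ of $s(\Delta)$ is then Hodge generic of positive
dimension, so $H_Y=H$ by (M3). Replacing $\Delta$ by a smaller disc,
possibly with another center, we may assume that
$s(\Delta)\subset Y^\circ$. The Zariski-closure $W$ of the horizontal disc
is contained in $\Sigma$. By Lemma~\ref{submersive}, applied to $h^{-1}W$,
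the map $\kappa_{|W}$ is a submersion at some smooth point. Hence
$\kappa(\Sigma_{|U})$ contains an open subset of $H$. This contradicts
\eqref{sard} and proves the claim.

Each irreducible component of $A$ is therefore covered by the preimages of
countably many strict special subvarieties. By Baire's theorem it is
contained in one of these preimages. So the image of $A$ in $S$ lies in a
finite union $Z$ of strict special subvarieties. The bound on the length
follows from \eqref{slice} and Proposition~\ref{algebraic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
With $E$ as in Lemma~\ref{orbit}, the germ $\Deg(\Lambda)$ is the germ of
$\Deg(E)$ at a point over $s$. Apply Proposition~\ref{key}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lci}]
By Theorem~\ref{main}, the germ $\Hdg(\Lambda)$ is smooth of codimension
$c(\Lambda)$ away from $s$. As it has positive dimension, all its
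irreducible components have this codimension. It is defined by
$c(\Lambda)$ equations, so it is a complete intersection, and in
particular Cohen-Macaulay. Serre's criteria show that it is reduced, and
that it is normal if its dimension is at least two.
\end{proof}

\section{Envelopes and counting: proof of Theorem~\ref{count}} \label{proofcount}

In this section $Z$ is the set given by Proposition~\ref{key}.

\subsection{Algebraic families of classes}

\begin{prop} \label{envelope}
Let $t\mapsto(\lambda(t),s(t))\in V_\RR\times(U-Z)$ be a real analytic map
on an open interval, such that $\lambda(t)$ has type $(0,0)$ at $s(t)$.
Suppose that $s$ is not constant and that the image of $\lambda$ lies in
a complex algebraic curve. Then $\lambda(t)$ is transverse at $s(t)$ for
some $t$.
\end{prop}

\begin{proof}
Extend $\lambda$ and $s$ holomorphically to a disc $\Delta$ centered on
the interval. The relation $\lambda(t)\in F^0_{s(t)}V$ persists on
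$\Delta$. Let $Y$ be the Zariski-closure of $s(\Delta)$. After moving the
center along the interval and shrinking $\Delta$, we may assume that
$s(\Delta)\subset Y^\circ-Z$. Let $C\subset V$ be the Zariski-closure of
$\lambda(\Delta)$, which is a point or an irreducible curve. Put
$\gamma(t)=(s(t),1)$. Let $W\subset P$ and $W'\subset P\times C$ be the
Zariski-closures of the images of $\gamma$ and of $(\gamma,\lambda)$.

Each of the following holds for $t$ outside a discrete subset of $\Delta$.
\begin{itemize}
\item[(a)] $W$ is smooth at $\gamma(t)$ and
$d\kappa(T_{\gamma(t)}W)=\fh_Y$.
\item[(b)] $W'$ is smooth at $(\gamma(t),\lambda(t))$, and $W'\to W$ is a
submersion there.
\item[(c)] $T_{\lambda(t)}C=\CC\lambda'(t)$.
\item[(d)] $\Phi$ is transverse to $E_Y$ at $s(t)$.
\end{itemize}
Indeed, (a) is Lemma~\ref{submersive}. Statement (b) follows from generic
smoothness of the dominant map $W'\to W$, as the disc is Zariski-dense in
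$W'$. Statement (c) is clear. For (d), the disc $s(\Delta)$ lies in
$\Phi^{-1}(E_Y)$ by (M2), and $\Deg(E_Y)$ is discrete over $S-Z$ by
Proposition~\ref{key}.

Fix a real $t$ satisfying (a)--(d), and omit it from the notation. The
subset of $P\times C$ where the vector lies in the step $F^0$ of the
filtration $r(p)$ is Zariski-closed. It contains the disc, hence $W'$. In
the coordinates $(u,h,w)\in U\times H\times C$ its equation is
$h^{-1}w\in F^0_uV$. Differentiating at $(s,1,\lambda)$, we find that
every tangent vector $(v,\xi,\dot w)$ to $W'$ satisfies
\begin{equation} \label{derivative}
\dot w-\xi\lambda\equiv d\Phi(v)\lambda \pmod{F^0V}.
\end{equation}

Put $R=d\Phi(T_sS)\lambda+F^0V$. Applied to the tangent vector
$(s',0,\lambda')$ of the disc, \eqref{derivative} gives $\lambda'\in R$.
By (c), every $\dot w$ occurring in \eqref{derivative} then lies in $R$.
By (a) and (b), every $\xi\in\fh_Y$ occurs in \eqref{derivative}. Hence
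$\fh_Y\lambda\subset R$. On the other hand, (d) says that $\fh_Y$ and
$d\Phi(T_sS)$ together span $\fh/F^0\fh$. Since
$(F^0\fh)\lambda\subset F^0V$, we obtain $\fh\lambda\subset R$. This is
the criterion \eqref{criterion}.
\end{proof}

\subsection{Heights of Hodge classes}
Let $b_s$ be the Hodge metric on $V_\RR$ at $s$. For a real class
$\lambda$ of type $(0,0)$ at $s$ one has
$b_s(\lambda,\cdot)=Q(\lambda,\cdot)$.

A \emph{Siegel set} of positive definite forms is given by a basis
$e_1,\dots,e_n$ of $V_\QQ$ and a constant $K$. It consists of the forms
with Gram matrix ${}^t u\,\delta\, u$, where $u$ is upper triangular
unipotent with entries bounded by $K$, and
$\delta=\operatorname{diag}(\delta_1,\dots,\delta_n)$ with
$0<\delta_i\leq K\delta_{i+1}$.

By \cite[Theorems~1.3 and 1.5, Section~4]{BKT}, the variety $S$ is covered
by finitely many connected and simply connected open sets $U$ with the
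following two properties. The set $U$ and the map $\Phi_{|U}$ are
definable in the o-minimal structure $\Rae$. The forms $b_s$, for
$s\in U$, lie in finitely many Siegel sets. These open sets are products
of discs and sectors in the charts of a normal crossing compactification.
We fix one of them, and a norm $|\cdot|$ on $V_\RR$. Bounds of the
following kind also appear in \cite{Urb}.

\begin{lem} \label{height}
There is a constant $K_0$ such that $|\lambda|\leq K_0\,Q(\lambda,\lambda)$
whenever $\lambda\in V_\ZZ$ has type $(0,0)$ at some point $s\in U$.
\end{lem}

\begin{proof}
We may assume that $b_s$ lies in a fixed Siegel set. Multiplying its basis
by an integer, we may also assume that $e_j\in V_\ZZ$. The implied
constants below depend only on this Siegel set. The Gram matrix
$B={}^tu\,\delta\, u$ satisfies
$$B_{jj}=\sum_{l\leq j}u_{lj}^2\,\delta_l\ll\delta_j,\qquad
|(B^{-1})_{ij}|=\Big|\sum_{l\geq\max(i,j)}
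(u^{-1})_{il}(u^{-1})_{jl}\,\delta_l^{-1}\Big|\ll\delta_j^{-1}.$$
The numbers $y_j=b_s(\lambda,e_j)=Q(\lambda,e_j)$ are integers. By the
Cauchy-Schwarz inequality,
$$|y_j|\leq y_j^2\leq Q(\lambda,\lambda)B_{jj}\ll Q(\lambda,\lambda)\,\delta_j .$$
The coordinates of $\lambda$ in the basis $(e_i)$ are the sums
$\sum_j(B^{-1})_{ij}y_j$, and so are $O(Q(\lambda,\lambda))$.
\end{proof}

\subsection{End of the proof}
We use the following case of \cite[Corollary~7.2]{HP}, a refinement of the
Pila-Wilkie theorem.

\begin{theor}[Habegger-Pila] \label{HP}
Let $\cX\subset\RR^a\times\RR^b$ be definable in $\Rae$, and let
$\varepsilon>0$. There is a constant $K_1$ with the following property.
Suppose that, for some $T\geq1$, more than $K_1T^\varepsilon$ points
$z\in\RR^b$ satisfy $(y,z)\in\cX$ for some $y\in\ZZ^a$ with $|y|\leq T$.
Then there is a real analytic map $(y,z):(0,1)\to\cX$ with $y$
semi-algebraic and $z$ non-constant.
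\end{theor}

Let $\cX$ be the set of pairs $(\lambda,s)\in V_\RR\times(U-Z)$ such that
$\lambda\in F^0_sV$ and \eqref{criterion} fails. It is definable, because
$\Phi_{|U}$ and its derivative are. The image of a semi-algebraic arc in
$V_\RR$ lies in a complex algebraic curve. So, by
Proposition~\ref{envelope}, the set $\cX$ contains no arc as in the
conclusion of Theorem~\ref{HP}. Taking $K_0\geq1$ in Lemma~\ref{height},
we see that at most $K_1(K_0T)^\varepsilon$ of the points counted by
$N(T)$ lie in $U$. Summing over the finitely many sets $U$ proves
Theorem~\ref{count}. \qed

\section{Surfaces in $\PP^3$: proof of Corollary~\ref{surfaces}} \label{proofsurfaces}

Let $\VV$ be the variation on $U_d$ with fibers
$H^2(X,\ZZ(1))_{\rm prim}$, polarized by minus the intersection form. Its
algebraic monodromy group is the full special orthogonal group
\cite{Bea}. Hence $\G^\ad$ is simple and $\fh=\mathfrak{so}(V)$. For a
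Hodge space $\Lambda\subset V_\RR$, the map $\fh\to\Hom(\Lambda,V/F^0V)$
is surjective: given $\lambda_0\in\Lambda$ and $w\in V^{-1,1}$, the element
$Q(\lambda_0,\cdot)w-Q(w,\cdot)\lambda_0$ of $\fh$ restricts to
$Q(\lambda_0,\cdot)w$ on $\Lambda$. Therefore
$c(\Lambda)=p_g\dim\Lambda$.

By Griffiths' infinitesimal Torelli theorem \cite[Chapter~6]{Voi}, the
kernel of the differential of the period map is the tangent space to the
$\PGL_4$-orbit, which has dimension $15$. Through each point of
$U_d(\Qbar)$ choose a linear subspace of codimension $15$, defined over
$\Qbar$ and transverse to the orbit at that point. Keep the open subset of
it which lies in $U_d$ and is transverse to the orbits. By noetherianity
we obtain finitely many smooth irreducible subvarieties $S_i\subset U_d$,
defined over $\Qbar$, such that the maps
$$\PGL_4\times S_i\to U_d$$
are \'etale and their images cover $U_d$. Each $S_i$ is Hodge generic in
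$U_d$ and satisfies \eqref{hyp}. Let $Z^{(i)}\subset S_i$ be the set given
by Theorems~\ref{main} and \ref{count}. None of its points is Hodge
generic, so all the $Z^{(i)}$ lie in a finite union $Z_d$ of strict special
subvarieties of $U_d$. Special subvarieties are stable under $\PGL_4$.
Hence every $X\in U_d-Z_d$ is projectively equivalent to a point $s$ of
some $S_i-Z^{(i)}$. The Hodge loci at $X$ are the products of those at $s$
with a germ of $\PGL_4$.

Assertion (3) now follows from Theorem~\ref{count}. Assertion (1) follows
from Corollary~\ref{lci}, because the Hodge locus of $\lambda$ in $S_i$
has dimension at least
$$\dim S_i-p_g=\binom{d+3}{3}-16-\binom{d-1}{3}=2d^2-14\geq2 .$$

It remains to prove (2). Let $\Theta\subset S_i$ be the set of points $s$
at which the map
$$T_sS_i\to\Hom(\NS_0(X_s),H^2(X_s,\cO_{X_s}))$$
is not surjective. By Griffiths' description of $d\Phi$, these are the
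points where the Hodge space $\NS_0(X_s)\otimes\RR$ is not transverse.
The space $V_\QQ$ has countably many subspaces. By Theorem~\ref{main},
each of them is a non-transverse Hodge space only on a discrete subset of
the preimage of $S_i-Z^{(i)}$ in $\tilde S_i$. Hence $\Theta-Z^{(i)}$ is
countable.

The displayed map is the cup product of Kodaira-Spencer classes with Chern
classes in $H^1(X_s,\Omega^1_{X_s})$. It is defined algebraically, so
$\Theta$ is stable under $\operatorname{Aut}(\CC/\Qbar)$. Suppose that
$s\in\Theta-Z^{(i)}$ is not a $\Qbar$-point. Its conjugates are the
$\Qbar$-generic points of an irreducible subvariety of $S_i$ of positive
dimension. This subvariety contains $s$, so it is not contained in
$Z^{(i)}$. Uncountably many conjugates of $s$ therefore lie in
$\Theta-Z^{(i)}$, a contradiction. Thus
$\Theta-Z^{(i)}\subset S_i(\Qbar)$, which proves (2). \qed

\end{document}
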